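# Braid operators, quantum tori and the Schur index of gauge theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Córdova and Shao conjectured that the Schur index of a four-dimensional $\mathcal N=2$ theory is the trace, in a quantum torus, of a product of quantum dilogarithms over its BPS spectrum. For a gauge theory, the index is an explicit integral over the gauge group. We prove the conjecture for pure gauge theories of all simply-laced types, and for all special unitary quiver gauge theories with fundamental and bifundamental matter. We also prove that the trace converges, and we compute it in the presence of Wilson lines. The proof writes the product of dilogarithms in terms of rank one operators on a half quantum group. After doubling, these operators generate a braid group action.

## 1 Introduction

Weyl's integration formula turns the integral of a character over a compact group into the constant term of a Laurent polynomial. Córdova and Shao [CS] predicted a non-commutative counterpart, in which the constant term is taken in a quantum torus. We prove their prediction for a large class of gauge theories.

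Let $G$ be a compact, simply connected, simply-laced semisimple group of rank $r$. Let $(V_f)_{f\in\mathcal F}$ be a finite family of representations, possibly empty. We assume that each $V_f$ is of one of two kinds:

- *fundamental*: the defining representation of a factor $SU(N)$ of $G$, or its dual;
- *bifundamental*: a tensor product of fundamental representations of two different factors.

These data determine a quiver, the BPS quiver. Let $S$ be the product of quantum dilogarithms along a maximal green sequence of this quiver, and let $\overline S$ be the same product with all charges reversed. Section 2 gives the definitions. Our main result is the following.

**Theorem** (Thm. 7.2). *The coefficients of $S$ tend to $0$ $q$-adically, and*
$$
(q)_\infty^{2r}\,\mathrm{Tr}\big(S\,\overline S\big)=\int_G\frac{\prod_{n\ge1}\det(1-q^n\mathrm{Ad}\,g)^2}{\prod_{f}\prod_{n\ge0}\det_{V_f}(1+q^{n+\frac12}u_fg)\,\det_{V_f}(1+q^{n+\frac12}u_f^{-1}g^{-1})}\,dg. \tag{1}
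$$

Here $dg$ is the normalized Haar measure. The right side is the Schur index, with flavor fugacities $-u_f$.

*Context.* In [CS], the conjecture is proved for free theories and for QED, and it is tested for $SU(2)$ with at most three flavors. The conformal theory with four flavors is left aside there because of a convergence problem. Córdova, Gaiotto and Shao [CGS] proposed to expand $S$ before taking the trace, as we do, and extended the conjecture to line defects. Physical arguments appear in [CSVY]. An operator-theoretic framework, with examples, is developed in [GT], [AG] and [Gai]. We know of no earlier proof of (1) for a simple group of rank at least two.

The BPS quiver of a pure gauge theory is the quiver of the $Q$-system. Its conserved quantities are relativistic Toda Hamiltonians, and they model the Wilson lines [DFK], [Wil]. In type $A$, Schrader and Shapiro [SS] realized Baxter operators, including bifundamental ones, as sequences of mutations. Our treatment of matter uses their idea, and the physical expectation that heavy matter contributes a function of the Wilson lines (see [AG]).

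*New results.* Paganelli [Pag] proved that the bicharacter built from the inverse quantum Cartan matrix is invariant under the braid group. In [Pag], invariance reduces a whole family of exchange relations to a single one, and our proof contains a similar reduction.

The charge lattice of a pure gauge theory is the lattice of coinvariants of that braid action. The invariance theorem shows that the monomials one divides by commute by a rule involving only the Cartan matrix (Lemma 2.5). Using two auxiliary variables that obey this rule, we prove one exchange relation in rank one (Proposition 3.3). An automorphism of the quantum torus then carries it along the whole green sequence. As a result, every coefficient of the series $S_0$ of the pure theory is a finite-dimensional trace (Theorem 4.3).

After doubling, the rank one operators become Lusztig's braid operators. This gives the following result, where $W_\chi$ is the Wilson line of a character $\chi$.

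**Theorem** (Thm. 6.1). *For all characters $\chi,\chi'$ of $G$,*
$$
(q)_\infty^{2r}\,\mathrm{Tr}\big(W_\chi S_0\;\overline{W_{\chi'}S_0}\big)=\int_G\chi(g)\,\chi'(g^{-1})\prod_{n\ge1}\det(1-q^n\mathrm{Ad}\,g)^2\,dg .
$$

We work throughout with the standard BPS quiver of [ACC]. Non simply-laced groups and other matter representations are not treated.

*Organization.* Section 2 introduces the quantum torus and the series $S$. Section 3 studies the rank one operators, and Section 4 expresses $S_0$ and the Wilson lines through them. Section 5 constructs the braid group action. Pure gauge theories are treated in Section 6, and matter in Section 7.

## 2 Quantum tori and spectrum generators

We first define the left side of (1). We then describe the spectrum of a pure gauge theory by the inverse quantum Cartan matrix, and we extract from [Pag] the commutation rule used in Section 3.

Let $\mathbb K=\mathbb Q((v))$, with its absolute value $|v|<1$, and let $q=v^2$. We write
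$$
[n]=\frac{v^n-v^{-n}}{v-v^{-1}},\qquad (z)_n=\prod_{k=0}^{n-1}(1-q^kz),\qquad \mathbb E(z)=\frac1{(-vz)_\infty}=\sum_{n\ge0}\frac{(-vz)^n}{(q)_n}.
$$
If $z'z=qzz'$, then $\mathbb E(z+z')=\mathbb E(z)\mathbb E(z')$.

Let $(\alpha_i)_{i\in I}$ be the simple roots of $G$, with $I=\{1,\dots,r\}$. Let $Q\subset P$ be the root and weight lattices, and $x\cdot y$ the invariant form, so that $\alpha_i\cdot\alpha_j=C_{ij}$. We two-color the Dynkin diagram and number the vertices of one color first.

### Green sequences

Consider the lattice
$$
\Lambda=\{(x,y)\in P\oplus P\mid y-x\in Q\},\qquad \langle(x,y),(x',y')\rangle=x\cdot y'-y\cdot x'.
$$
We call $y-x$ the *magnetic charge* of $(x,y)$. Extend the form by zero to $\Lambda\oplus\mathbb Z^{\mathcal F}$, and let $(\phi_f)$ be the standard basis of $\mathbb Z^{\mathcal F}$. The quantum torus has a $\mathbb K$-basis $(X_\gamma)$ indexed by this lattice, with $X_\gamma X_{\gamma'}=v^{\langle\gamma,\gamma'\rangle}X_{\gamma+\gamma'}$. We put $u_f=X_{\phi_f}$.

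The BPS quiver [ACC] has vertices
$$
a_i=(\alpha_i,0),\qquad b_i=(0,\alpha_i),\qquad \gamma_f=(\varpi_f,\varpi_f)+\phi_f,
$$
where $\varpi_f$ is the lowest weight of $V_f$. Its exchange matrix is given by $\langle\,,\rangle$. Let $\mathcal B$ be the set of these vectors and $\mathcal C$ the monoid they generate. Series supported in finitely many translates of $\mathcal C$ form an algebra.

The *mutation* of a basis at one of its vectors $\gamma$ replaces $\gamma$ by $-\gamma$, and every other vector $\gamma'$ by $\gamma'+\max(0,\langle\gamma',\gamma\rangle)\gamma$. A *green sequence* is a sequence of mutations, starting from $\mathcal B$, at vectors $\gamma_1,\dots,\gamma_m$ of $\mathcal C$. It is *maximal* if the final basis lies in $-\mathcal C$. Its *product* is $\mathbb E(X_{\gamma_1})\cdots\mathbb E(X_{\gamma_m})$.

**Theorem 2.1** ([DWZ], [Kel]). *Every vector of a basis reached by a green sequence lies in $\mathcal C$ or in $-\mathcal C$. Two green sequences with the same final basis have the same product. All maximal green sequences have the same product.*

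**Definition 2.2.** The *spectrum generator* $S$ is the product of a maximal green sequence. We write $S_0$ for it when $\mathcal F=\emptyset$. For two series $Z=\sum z_\gamma X_\gamma$ and $Z'=\sum z'_\gamma X_\gamma$ whose coefficients tend to $0$, we set
$$
\mathrm{Tr}\big(Z\,\overline{Z'}\big)=\sum_{\gamma-\gamma'\in\mathbb Z^{\mathcal F}}z_\gamma z'_{\gamma'}\,u^{\gamma-\gamma'}.
$$

This is the trace of [CS]. It keeps the central monomials in the product of $Z$ with $\overline{Z'}=\sum z'_\gamma X_{-\gamma}$.

### Inverse quantum Cartan matrices

From here to the end of Section 5, $G$ is simple and $\mathcal F=\emptyset$. Let $h$ be the Coxeter number and $x^*=-w_0x$. Put $Ax=2x-\sum_i(x\cdot\alpha_i)\alpha_i$, so that $A\alpha_i=\sum_{j\sim i}\alpha_j$. The maps
$$
\pi(x,y)=(Ax-y,\,x),\qquad \sigma(x,y)=(y,\,2y-x)
$$
are automorphisms of $\Lambda$ preserving $\langle\,,\rangle$. Hence they act on the quantum torus. We put $\mathbb E_a=\prod_i\mathbb E(X_{a_i})$ and $\mathbb E_b=\prod_i\mathbb E(X_{b_i})$. In each product the factors commute.

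**Proposition 2.3.** *We have $\pi^ka_i\in\mathcal C$ for $0\le k<h$, and $\pi^h(x,y)=(-x^*,-y^*)$. Moreover,*
$$
S_0=\mathbb E_a\,\pi(\mathbb E_a)\cdots\pi^{h-1}(\mathbb E_a).
$$

*Proof.* Let $\sum_k\tilde c_{ij}(k)z^k$ be the entries of $(z+z^{-1}-A)^{-1}$. We have $\pi b_i=-a_i$ and
$$
\pi^{k+1}a_i=-\pi^{k-1}a_i+\sum_{j\sim i}\pi^ka_j. \tag{2}
$$
The $\tilde c_{ij}$ satisfy the same recursion, so $\pi^ka_i=\sum_j\big(\tilde c_{ij}(k+1)a_j+\tilde c_{ij}(k)b_j\big)$ for $k\ge0$. It is known that $\tilde c_{ij}(k)=\tilde c_{ij^*}(h-k)\ge0$ for $0\le k\le h$ [FO, §4]. This gives the first two claims.

Mutating $\mathcal B$ at all the $a_i$ gives $\pi\mathcal B$. As $\pi$ preserves the form, mutating $\pi^k\mathcal B$ at all the $\pi^ka_i$ gives $\pi^{k+1}\mathcal B$. After $h$ rounds we reach $-\mathcal B$. ∎

### Braid monomials

Let $\mathcal M'$ be the free abelian group on symbols $\Psi_{i,k}$, with $i\in I$ and $k\in\mathbb Z$. The braid operator $T_i'$ fixes $\Psi_{j,k}$ for $j\ne i$, and multiplies $\Psi_{i,k}$ by
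$$
\tau_{i,k}=\Psi_{i,k}^{-1}\Psi_{i,k-2}^{-1}\prod_{j\sim i}\Psi_{j,k-1}.
$$
By (2), the map $\Psi_{i,k}\mapsto\pi^ka_i$ identifies $\mathcal M'/\langle\tau_{i,k}\rangle$ with the charge lattice $\mathbb Z\mathcal B$.

Let $\Omega'$ be the skew-symmetric bicharacter with $\Omega'(\Psi_{i,k},\Psi_{j,k+m})=-\sum_{\ell\ge1}\tilde c_{ij}(m-2\ell+1)$ for $m\ge0$. In the next two statements, the parity of the second index is prescribed by the color of the first.

**Theorem 2.4** ([Pag, §3 and §6]). *The bicharacter $\Omega'$ is invariant under the $T_i'$, and $\Omega'(\tau_{i,k}\tau_{i,k+2}^{-1},\Psi_{j,l})=2\delta_{ij}\delta_{kl}$.*

**Lemma 2.5.** *For $k<l$ we have $\Omega'(\tau_{i,k},\tau_{j,l})=-C_{ij}$.*

*Proof.* Invariance under $T_i'$ gives $\Omega'(\tau_{i,k},\Psi_{j,l})=0$ for $j\neq i$. By definition $\Omega'(\tau_{i,k},\Psi_{i,k})=1$. The second part of Theorem 2.4 then shows that $\Omega'(\tau_{i,k},\Psi_{i,l})=1$ for all $l\ge k$. It remains to expand $\tau_{j,l}$. ∎

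Thus, in the quantum torus of $\Omega'$ with parameter $v^{-1}$, we have $\tau_{i,k}\tau_{j,l}=v^{\alpha_i\cdot\alpha_j}\tau_{j,l}\tau_{i,k}$ for $k<l$. These are the relations of Feigin's realization of a half quantum group [Ber]: the sums $\sum_k\tau_{j,k}$ over a window of values of $k$ satisfy the quantum Serre relations.

Let $s$ and $t$ be monomials $\tau_{i,k}$ lying before and after the window. If $\xi$ is a homogeneous polynomial of degree $|\xi|\in Q$ in these sums, then
$$
s\xi=v^{\alpha_i\cdot|\xi|}\xi s,\qquad \xi t=v^{\alpha_i\cdot|\xi|}t\xi,\qquad st=qts. \tag{3}
$$
From this subsection we keep only the relations (3). They make sense for any symmetric Cartan matrix.

## 3 An exchange relation in rank one

We attach to each vertex $i$ two families of operators on a half quantum group, one acting from the right and one from the left. Their products in the two orders turn out to be related by a mutation.

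A symmetric form on a $\mathbb K$-vector space is *positive* if $(\xi,\xi)$ has a positive lowest coefficient for every $\xi\neq0$. Then $\|\xi\|=|(\xi,\xi)|^{1/2}$ is an ultrametric norm, and an orthogonal sum carries the maximum norm. In finite dimension, $|\mathrm{tr}\,M|\le\|M\|$ and $\|M^*M\|=\|M\|^2$.

Let $\tilde{\mathbf f}$ be Lusztig's algebra for a symmetric generalized Cartan matrix containing $C$. Let $\mathbf f$ be the subalgebra generated by the $\theta_i$ with $i\in I$. Our $v$ is the $v^{-1}$ of [Lus]. Lusztig's form is positive, and it is invariant under the anti-automorphism fixing the generators, which we call *reversal* [Lus, 1.2.8, 14.2.3].

Let $R_i,L_i$ be right and left multiplication by $\theta_i$. On elements of degree $x$ we have [Lus, 1.2.13]
$$
R_i^*R_j=v^{-C_{ij}}R_jR_i^*+\frac{\delta_{ij}}{1-q},\qquad [R_i^*,L_j]=[L_i^*,R_j]=\delta_{ij}\frac{v^{-\alpha_i\cdot x}}{1-q}, \tag{4}
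$$
and the first relation also holds for the $L_i$. It follows that $\tilde{\mathbf f}$ is the orthogonal sum of the spaces $(\ker R_i^*)\,\theta_i^{(a)}$. For $\xi_0\in\ker R_i^*$ we have $\|\xi_0\theta_i^{(a)}\|=\|\xi_0\|$.

**Definition 3.1.** For $i\in I$, $d\in\mathbb Z$ and $\xi_0\in\ker R_i^*$, set
$$
K^R_{i,d}\big(\xi_0\theta_i^{(a)}\big)=\frac{(-v)^m\,v^{am}}{(q)_a}\,\xi_0\theta_i^{(m)},\qquad m=a-d,
$$
with value $0$ if $m<0$. Let $K^L_{i,d}$ be the conjugate of $K^R_{i,d}$ by reversal.

Both operators lower the degree by $d\alpha_i$ and have norm at most $\min(1,|v|^{-d})$. An operator commuting with $R_i$ and $R_i^*$ commutes with $K^R_{i,d}$, and likewise on the left. Hence $K^R_{i,d}$ and $K^L_{j,d'}$ commute for $i\ne j$.

Fix $i$ and put $\vartheta=(1-q)\theta_i$. Adjoin to $\tilde{\mathbf f}$ invertible elements $s,t$ subject to (3). Lusztig's twisted coproduct gives homomorphisms
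$$
\Delta^R:\vartheta\mapsto\vartheta+t,\qquad \Delta^L:\vartheta\mapsto s+\vartheta,
$$
which fix the other generators. We let $\Delta^R$ fix $s$ and $\Delta^L$ fix $t$. The coefficient of $t^k$ in $\Delta^R$ is a scalar multiple of $(R_i^*)^k$, and similarly for $\Delta^L$.

**Lemma 3.2.** *For $\xi\in\tilde{\mathbf f}$,*
$$
\Delta^R(\xi)\,\mathbb E(v\vartheta t^{-1})=\sum_dv^{\binom d2}K^R_{i,d}(\xi)\,t^d,\qquad \mathbb E(vs^{-1}\vartheta)\,\Delta^L(\xi)=\sum_dv^{\binom d2}s^d\,K^L_{i,d}(\xi).
$$

*Proof.* Put $z=\vartheta t^{-1}$. Then $tz=q^{-1}zt$, so
$$
(\vartheta+t)\,\mathbb E(vz)=(1+z)\,\mathbb E(v^{-1}z)\,t=\mathbb E(vz)\,t.
$$
For $\xi=\xi_0\vartheta^a$ with $\xi_0\in\ker R_i^*$, the left side of the first formula is therefore $\xi_0\,\mathbb E(vz)\,t^a$. The formula now follows from $z^m=q^{\binom m2}\vartheta^mt^{-m}$, from $\theta_i^{(a)}=v^{\binom a2}\vartheta^a/(q)_a$, and from
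$$
\tbinom a2+m(m+1)-\tbinom m2=\tbinom{a-m}2+am+m.
$$
The second formula follows by reversal, extended by $s\leftrightarrow t$. ∎

Define two series of degree-preserving operators:
$$
M_i(Y)=\sum_dK^R_{i,d}K^L_{i,-d}\,Y^d,\qquad M_i'(Y)=\sum_dK^L_{i,d}K^R_{i,-d}\,Y^d.
$$

**Proposition 3.3.** *On the component of degree $x$, with $n=\alpha_i\cdot x$, there are operator-valued Laurent polynomials $Z_i^\pm(Y)$ such that*
$$
\begin{aligned}
(-v^{1-n}Y)_\infty M_i(Y)&=Z_i^-(Y),& (-v^{1-n}Y)_\infty M_i'(Y)&=Z_i^-(Y^{-1}),\\
(-v^{1+n}Y)_\infty M_i(Y)&=Z_i^+(Y),& (-v^{1+n}Y)_\infty M_i'(Y)&=Y^{-n}Z_i^+(Y^{-1}).
\end{aligned}
$$

*Proof.* For $\xi$ of degree $x$, put $\mathcal Z(\xi)=\mathbb E(vs^{-1}\vartheta)\,\Delta^R\Delta^L(\xi)\,\mathbb E(v\vartheta t^{-1})$. By (3), $\mathbb E(vs^{-1}(\vartheta+t))=\mathbb E(vs^{-1}t)\,\mathbb E(vs^{-1}\vartheta)$. Applying Lemma 3.2 twice gives the first identity below, and reversal gives the second:
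$$
\begin{aligned}
\sum_{d,d'}v^{\binom d2+\binom{d'}2}s^{d'}K^R_{i,d}K^L_{i,d'}(\xi)\,t^d&=\mathbb E(vs^{-1}t)\,\mathcal Z(\xi),\\
\sum_{d,d'}v^{\binom d2+\binom{d'}2}s^{d'}K^L_{i,d'}K^R_{i,d}(\xi)\,t^d&=\mathcal Z(\xi)\,\mathbb E(vst^{-1}).
\end{aligned}
$$

Keep the terms whose middle factor has degree $x$. In $\mathcal Z(\xi)$ they form a finite sum, which we write as $\sum_dv^{d^2}s^{-d}Z_d(\xi)t^d$. For $\eta$ of degree $x$, put $\eta_d=v^{d^2}s^{-d}\eta t^d$. By (3),
$$
vs^{-1}t\cdot\eta_d=v^{-n}\eta_{d+1},\qquad \eta_d\cdot vst^{-1}=v^{-n}\eta_{d-1}.
$$
This proves the first line of the statement, with $Z_i^-(Y)=\sum_dZ_dY^d$.

The rational function $\beta(Y)=(-v^{1-n}Y)_\infty/(-v^{1+n}Y)_\infty$ satisfies $\beta(Y^{-1})=Y^{-n}\beta(Y)$. So the second line holds with $Z_i^+=Z_i^-/\beta$. This is clearly a Laurent polynomial if $n\le0$.

If $n>0$, then $\beta$ is a polynomial with simple zeros $-v^{n-1},-v^{n-3},\dots,-v^{1-n}$. By the norm bound, $M_i$ and $M_i'$ converge for $0<|Y|\le1$. The first line then shows that $Z_i^-$ vanishes at the zeros of $\beta$ with $|Y|\le1$, and at their inverses. Hence $\beta$ divides $Z_i^-$. ∎

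## 4 Spectrum generators and Wilson lines as traces

We now assemble the operators of Section 3 into series in the quantum torus. Transporting the exchange relation by powers of $\pi$ identifies these series with $S_0$ and with its products by Wilson lines.

Let $V$ be an irreducible representation of $G$, with lowest weight $\varpi$ and character $\chi_V$. Add to $I$ a vertex $0$ with $C_{0i}=\varpi\cdot\alpha_i$, and put $B=B_V=\mathbf f\theta_0\mathbf f\subset\tilde{\mathbf f}$. We grade $B$ by $P$, with $|\theta_0|=\varpi$. For the trivial representation $\mathbf 1$ we identify $B$ with $\mathbf f$.

Let $B^R=B\cap\bigcap_{i\in I}\ker R_i^*$, and define $B^L$ likewise. By (4), positivity and induction on the degree, multiplication $B^R\otimes\mathbf f\to B$ is a bijective isometry.

In the enlarged Kac–Moody algebra, the part of degree one at the vertex $0$ is the representation $V$. By [Lus, 33.1.3] and the PBW theorem, $\mathrm{ch}\,B=\chi_V\,\mathrm{ch}\,\mathbf f$. Hence $B^R$ has character $\chi_V$, and by reversal so has $B^L$.

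**Definition 4.1.** For $d=\sum d_i\alpha_i$, put $K^R_d=K^R_{1,d_1}\cdots K^R_{r,d_r}$, and define $K_d^L$ likewise. Set
$$
c_V(x,y)=\mathrm{tr}\big(K^R_{y-x}K^L_{x-y}\mid B_x\big),\qquad \Sigma_V=\sum_{x,y}c_V(x,y)\,X_{(x,y)}.
$$

The series $\Sigma_V$ is supported in $(\varpi,\varpi)+\mathcal C$, and $|c_V(x,y)|\le1$.

**Lemma 4.2.** *We have $\mathbb E_b^{-1}\Sigma_V=\sigma(\Sigma_V\mathbb E_a^{-1})$ and $\mathbb E_a^{-1}\Sigma_V=\pi(\Sigma_V\mathbb E_b^{-1})$.*

*Proof.* Left and right operators at different vertices commute. Together with cyclicity of the trace, this gives
$$
\begin{aligned}
\sum_dc_V(x,x+d)\,Y^d&=\mathrm{tr}\big(M_1(Y_1)\cdots M_r(Y_r)\mid B_x\big),\\
\sum_dc_V(x+d,x)\,Y^d&=\mathrm{tr}\big(M'_1(Y_1)\cdots M'_r(Y_r)\mid B_x\big).
\end{aligned}
$$
Put $n_i=\alpha_i\cdot x$. Multiplying $\Sigma_V$ by $X_{b_i}$ on the left (resp. right) multiplies the first series by $v^{-n_i}Y_i$ (resp. $v^{n_i}Y_i$). Multiplying $\Sigma_V$ by $X_{a_i}$ on the left (resp. right) multiplies the second series by $v^{n_i}Y_i$ (resp. $v^{-n_i}Y_i$).

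Let $z^\pm(x,d)$ be the coefficient of $Y^d$ in $\mathrm{tr}(Z_1^\pm(Y_1)\cdots Z_r^\pm(Y_r)\mid B_x)$. Proposition 3.3 gives
$$
\begin{aligned}
\mathbb E_b^{-1}\Sigma_V&=\sum z^-(x,d)X_{(x,x+d)},&\Sigma_V\mathbb E_a^{-1}&=\sum z^-(x,d)X_{(x-d,x)},\\
\Sigma_V\mathbb E_b^{-1}&=\sum z^+(x,d)X_{(x,x+d)},&\mathbb E_a^{-1}\Sigma_V&=\sum z^+(x,d)X_{(Ax-x-d,x)}.
\end{aligned}
$$
Finally, $\sigma(x-d,x)=(x,x+d)$ and $\pi(x,x+d)=(Ax-x-d,x)$. ∎

**Theorem 4.3.** *We have $S_0=\Sigma_{\mathbf 1}$.*

*Proof.* Write $\Sigma=\Sigma_{\mathbf 1}$. For $0\le k\le h$, put
$$
G_k=\mathbb E_a\,\pi(\mathbb E_a)\cdots\pi^{k-1}(\mathbb E_a),\qquad H_k=\pi^{1-k}(\mathbb E_b)\cdots\pi^{-1}(\mathbb E_b)\,\mathbb E_b.
$$
All factors are supported in $\mathcal C$, by Proposition 2.3 and the identity $\pi^{-j}b_i=\pi^{h-1-j}a_{i^*}$.

We claim that $G_k^{-1}\Sigma=\pi^k(\Sigma H_k^{-1})$. This is trivial for $k=0$. If it holds for some $k<h$, Lemma 4.2 gives
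$$
G_{k+1}^{-1}\Sigma=\pi^k\big(\mathbb E_a^{-1}\Sigma H_k^{-1}\big)=\pi^k\big(\pi(\Sigma\mathbb E_b^{-1})\,H_k^{-1}\big)=\pi^{k+1}\big(\Sigma H_{k+1}^{-1}\big).
$$
Every product here is a product of series supported in $\mathcal C$, so these steps are legitimate.

For $k=h$ we find that $S_0^{-1}\Sigma$ is supported both in $\mathcal C$ and in $\pi^h\mathcal C=-\mathcal C$. It therefore equals its constant term, which is $1$. ∎

Call a Laurent polynomial $W$ *conserved* if $W\mathbb E_b=\mathbb E_b\,\sigma(W)$. This says that $W$ is invariant under the time evolution of the quantum $Q$-system. The *electric part* of $W$ is its component of magnetic charge zero. We view it in $\mathbb K[P]$ through $X_{(x,x)}\mapsto e^x$.

**Lemma 4.4.** *A conserved element is determined by its electric part.*

*Proof.* Let $W\ne0$ be conserved, and let $d$ be minimal, for the dominance order, among the magnetic charges occurring in $W$. The component of charge $d$ satisfies $W_d=\sigma(W_d)$. But $\sigma$ translates its finite support by $(d,d)$. Hence $d=0$, and the electric part of $W$ is non-zero. ∎

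The *Wilson line* $W_\chi$ is the conserved element with electric part $\chi$. The next result shows that it exists whenever $\chi$ is a linear combination of characters.

**Proposition 4.5.** *The element $W_{\chi_V}$ exists, and $\Sigma_V=W_{\chi_V}S_0$.*

*Proof.* Let $w\in B^L$ be homogeneous, and fix $i$. By (4), the element $Dw=\vartheta w-v^{\alpha_i\cdot|w|}w\vartheta$ lies in $B^L$. Hence $B^L\mathbf f$ is a left $\mathbf f$-module containing $\theta_0$, so it equals $B$. Comparing characters, we see that multiplication $B^L\otimes\mathbf f\to B$ is bijective.

Since $R_i^*$ preserves $B^L$, we can write
$$
\Delta^R(w)=\sum_{k\ge0}v^{\binom k2}g_{i,k}(w)\,t^k,\qquad \Delta^L(w)=w.
$$
Here $g_{i,k}$ is an operator on $B^L$ of degree $-k\alpha_i$, and $g_{i,0}=1$.

Next put $z=s^{-1}\vartheta$ and $w_k=s^{-k}D^kw$. By (3), $zw_k=q^k(w_{k+1}+w_kz)$. By induction,
$$
z^mw=\sum_kq^{\binom k2}\frac{(q)_m}{(q)_k(q)_{m-k}}\,w_kz^{m-k}.
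$$
Therefore
$$
\mathbb E(vz)\,w=\sum_{k\ge0}v^{\binom{k+1}2}s^{-k}h_{i,k}(w)\,\mathbb E(vz),
$$
where $h_{i,k}$ is a scalar multiple of $D^k$, and $h_{i,0}=1$.

For homogeneous $\xi\in\mathbf f$, Lemma 3.2 now gives
$$
\begin{aligned}
K^R_{i,m}(w\xi)&=\sum_{d+k=m}v^{-k(\alpha_i\cdot|\xi|-d)}\,g_{i,k}(w)\,K^R_{i,d}(\xi),\\
K^L_{i,-m}(w\xi)&=\sum_{d+k=m}v^{d(\alpha_i\cdot|w|+k)}\,h_{i,k}(w)\,K^L_{i,-d}(\xi).
\end{aligned}
$$
So $K^R_{i,m}K^L_{i,-m}$ changes $|w|$ only by multiples of $\alpha_i$. Its part preserving $|w|$ is
$$
\sum_{d+k=m}v^{d\,\alpha_i\cdot|w|-k\,\alpha_i\cdot|\xi|}\;g_{i,k}h_{i,k}\otimes K^R_{i,d}K^L_{i,-d}.
$$
Each vertex occurs once in $M_1\cdots M_r$, so only these parts contribute to its trace. Since $\langle(x',x'+k),(x,x+d)\rangle=d\cdot x'-k\cdot x$, we obtain $\Sigma_V=W\Sigma_{\mathbf 1}$, where
$$
W=\sum_{x'\in P,\ k\in Q_+}\mathrm{tr}\Big(\prod_ig_{i,k_i}h_{i,k_i}\;\Big|\;B^L_{x'}\Big)X_{(x',x'+k)}.
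$$
This is a Laurent polynomial with electric part $\chi_V$. The first identity of Lemma 4.2, applied to $V$ and to $\mathbf 1$, gives $\mathbb E_b^{-1}WS_0=\sigma(W)\,\mathbb E_b^{-1}S_0$. Hence $W$ is conserved. ∎

**Example 4.6.** For $SU(2)$, Definition 4.1 gives
$$
c_{\mathbf 1}(k\alpha,l\alpha)=\frac{(-v)^{k+l}q^{kl}}{(q)_k(q)_l}.
$$
These are the coefficients of $\mathbb E(X_a)\mathbb E(X_b)$. For the defining representation, with weights $\pm\omega$, the proof above gives the familiar Wilson line $X_{(-\omega,-\omega)}+X_{(-\omega,\omega)}+X_{(\omega,\omega)}$. ◇

## 5 A braid group action on the doubled space

The trace in (1) is quadratic in $S$, so we must understand the operators $K\otimes K$. We identify them with Lusztig's braid operators. We then decompose the space on which they act by a Plancherel formula.

Let $U$ be the quantum group of $G$ over $\mathbb K$. On vectors of weight $\mu$ we write $n=\alpha_i\cdot\mu$, so that $[E_i,F_j]=\delta_{ij}[n]$. A form on a weight module is *contravariant* if the weight spaces are orthogonal and the adjoint of $F_i$ on weight $\mu$ is $v^{n-1}E_i$. The simple module $V(\lambda)$ has a positive contravariant form [Lus, 19.1.2, 19.3.3]. Below, $\lambda$ runs over the dominant weights in $Q$. By $\mathfrak{sl}_2$-theory, a fixed element of $U$ has norm at most $|v|^{-O(|\lambda|)}$ on $V(\lambda)$.

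### Two commuting actions

Let $B=B_V$ and $B'=B_{V'}$, where the weights of $V$ and $V'$ lie in the same coset of $Q$. Consider the orthogonal sum
$$
\mathbb M=\bigoplus_{\mu,\mu'\in Q}\mathbb M[\mu,\mu'],\qquad \mathbb M[\mu,\mu']=\bigoplus_{y-x=\mu+\mu'}B_x\otimes B'_y.
$$
The *first action* keeps $\mu'$ fixed and has $\mu$ as its weight. It is given by
$$
F_i=R_i\otimes1+v^{n-1}\,1\otimes R_i^*,\qquad E_i=1\otimes R_i+v^{-n-1}R_i^*\otimes1. \tag{5}
$$
The *second action* is defined in the same way, with $L_i$ in place of $R_i$ and with $\mu,\mu'$ exchanged. For $B=B'=\mathbf f$, formula (5) is a limit of the tensor products of highest and lowest weight modules used in [Lus, Ch. 26].

**Lemma 5.1.** *These are commuting actions of $U$, and the form is contravariant for both.*

*Proof.* Contravariance is read off from (5). By (4),
$$
[E_i,F_j]=\delta_{ij}\,\frac{v^{1-n}-v^{1+n}}{1-q}=\delta_{ij}[n].
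$$
Write $F_i=F_i'+F_i''$ as in (5). The $F_i'$ satisfy the Serre relations. So do the $F_i''$, which are conjugate to the $1\otimes R_i^*$ by the operator $v^{-\mu\cdot\mu/2}$. Moreover $F_i''F_j'=v^{-C_{ij}}F_j'F_i''$. The twisted coproduct of $\mathbf f$ then shows that the $F_i$ satisfy the Serre relations. The same argument applies to the $E_i$.

Finally, compare the two actions. Two $F$'s commute, and so do two $E$'s. By (4), the commutator of the first $F_i$ with the second $E_j$ on $B_x\otimes B'_y$ is
$$
\frac{\delta_{ij}\,v^{-1}}{1-q}\big(v^{\alpha_i\cdot(\mu-y)}-v^{-\alpha_i\cdot(\mu'+x)}\big)=0.
$$
The remaining case follows by reversal. ∎

### Braid operators

Let $T_i$ be Lusztig's braid operator on finite-dimensional modules [Lus, 5.2.2, 39.4.3]. On an $i$-string of highest weight $N$ generated by $\eta$, it is given by
$$
T_iF_i^{(j)}\eta=(-1)^jv^{j(N-j+1)}F_i^{(N-j)}\eta. \tag{6}
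$$
On vectors of weight $\mu$ it satisfies
$$
T_iF_i=-v^nE_iT_i,\qquad T_iE_i=-v^{-n-2}F_iT_i,\qquad T_i=\sum_k(-v)^kF_i^{(n+k)}E_i^{(k)}. \tag{7}
$$
The first two identities are immediate from (6). For the third, put $l=N-j$. By the $q$-binomial theorem, the sum sends $F_i^{(j)}\eta$ to $F_i^{(l)}\eta$ times the coefficient of $Y^j$ in
$$
\prod_{m=0}^{l-1}(1+v^{l-1-2m}Y)\Big/\prod_{m=0}^{l}(1+v^{l+1-2m}Y)=(1+v^{l+1}Y)^{-1}.
$$

Let $\mathbb H$ be the completion of $\mathbb M[0,0]=\bigoplus_xB_x\otimes B'_x$. Define
$$
\mathsf T^R_i=(q)_\infty\sum_{d\in\mathbb Z}(-v)^d\,K^R_{i,d}\otimes K^R_{i,d},
$$
and define $\mathsf T_i^L$ likewise. The term of index $d$ has norm at most $|v|^{|d|}$, so these are bounded operators on $\mathbb H$.

**Proposition 5.2.** *Let $J$ be a homomorphism, for the first action, from $\mathbb M$ to a finite-dimensional $U$-module. For $\eta\in\mathbb M[0,0]$ we have $T_iJ(\eta)=J(\mathsf T_i^R\eta)$, where $J$ is applied term by term. The same holds for the second action and $\mathsf T_i^L$.*

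*Proof.* By reversal it suffices to treat the first action. We omit the index $i$. Fix $\mu'$ and homogeneous elements $\xi_0\in B$, $\xi_0'\in B'$ killed by $R^*$. Put $e_{a,b}=\xi_0\theta^{(a)}\otimes\xi_0'\theta^{(b)}$ and $J_{a,b}=J(e_{a,b})$. If $n$ is the $i$-weight of $e_{a,b}$, then
$$
\begin{aligned}
(1-q)Fe_{a,b}&=v^{-a}(1-q^{a+1})\,e_{a+1,b}+v^{n-b}\,e_{a,b-1},\\
(1-q)Ee_{a,b}&=v^{-b}(1-q^{b+1})\,e_{a,b+1}+v^{-n-a}\,e_{a-1,b}.
\end{aligned} \tag{8}
$$
We prove, for all $n$, that
$$
TJ_{a,b}=(q)_\infty\sum_{m-m'=a-b+n}\kappa\,J_{m,m'},\qquad \kappa=\frac{(-v)^{a+m'}v^{am+bm'}}{(q)_a(q)_b}. \tag{9}
$$
The case $n=0$ is the statement.

*Convergence.* With $\delta=n+a-b$, the relations (8) give
$$
\begin{aligned}
(1-q^a)J_{a,b}&=v^{a-1}(1-q)FJ_{a-1,b}-v^{1+\delta}J_{a-1,b-1},\\
(1-q^b)J_{a,b}&=v^{b-1}(1-q)EJ_{a,b-1}-v^{1-\delta}J_{a-1,b-1}.
\end{aligned}
$$
The vector $J_{a,b}$ vanishes unless $a-b$ lies in a fixed finite set. Use the first line if $\delta\ge0$ and the second otherwise. For $a+b$ large, $\|J_{a,b}\|$ is then at most $|v|$ times the largest norm at the two preceding values of $a+b$. Hence $J_{a,b}\to0$. The right side of (9) thus defines a linear map $\tilde T$ on the span of the $e_{a,b}$.

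*Equivariance.* We compare coefficients of $(q)_\infty(1-q)^{-1}J_{m,m'}$, using (8). In both $\tilde TFe_{a,b}$ and $-v^nE\tilde Te_{a,b}$, the coefficient is
$$
\kappa\,v^{n-b-m'}(1-q^b-q^{m'}),\qquad m-m'=a-b+n-1.
$$
In both $\tilde TEe_{a,b}$ and $-v^{-n-2}F\tilde Te_{a,b}$, it is
$$
\kappa\,v^{-n-a-m-1}(q^a+q^m-1),\qquad m-m'=a-b+n+1.
$$
All terms being regrouped have bounded coefficients, and $J_{m,m'}\to0$, so the regrouping is allowed. Thus $\tilde T$ and $TJ$ satisfy the same two intertwining relations from (7).

*The generator.* The vector $e_{0,0}$ generates the span under $E$ and $F$, so it remains to treat $a=b=0$. We have $E^{(k)}e_{0,0}=e_{0,k}$. The $q$-binomial theorem, applied to the two summands of $F$, gives
$$
F^{(n+k)}e_{0,k}=\sum_{l\ge0}\frac{v^{l^2}}{(q)_l}\,e_{n+k-l,\,k-l}.
$$
By (7), the coefficient of $J_{n+m',m'}$ in $TJ_{0,0}$ is
$$
(-v)^{m'}\sum_{l\ge0}\frac{(-1)^lq^{l(l+1)/2}}{(q)_l}=(-v)^{m'}(q)_\infty,
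$$
as required. ∎

Put $T=T_1\cdots T_r$. Let $\varepsilon(\lambda)$ be the trace of a Coxeter element on the zero weight space of the representation of $G$ with highest weight $\lambda$.

**Lemma 5.3.** *On $V(\lambda)[0]$ we have:*

1. *$T^h=v^{\lambda\cdot(\lambda+2\rho)}$;*
2. *the trace of $T$ is $\psi_\lambda:=\varepsilon(\lambda)\,q^{\lambda\cdot(\lambda+2\rho)/2h}$;*
3. *$\|T\|\to0$ as $\lambda\to\infty$.*

*Proof.* (1) This is well known, and we recall the argument. In the braid group, $T^h=T_{w_0}^2$ [BS]. The operator $T_{w_0s_i}$ conjugates $E_i,F_i$ to $E_{i^*},F_{i^*}$ [Jan, 8.20]. With (7), this shows that $v^{\mu\cdot\mu}T_{w_0}^2$ commutes with all the $F_i$, where $\mu$ denotes the weight. By (6), $T_{w_0}^2$ multiplies the highest weight vector by $(-v)^{2\rho\cdot\lambda}$. This exponent is even since $\lambda\in Q$.

(2) The trace is a Laurent polynomial in $v$. By (1), it is a constant times $v^{\lambda\cdot(\lambda+2\rho)/h}$. At $v=1$, the operator $T_i$ acts on the zero weight space as the reflection $s_i$. This determines the constant.

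(3) Consider the part of $V(\lambda)[0]$ lying in $i$-strings of highest weight $2k$. There $F_iE_i$ acts by $y_k=[k][k+1]$, and $T_i$ acts by $(-1)^kv^{k(k+1)}$. In particular $T_i$ is self-adjoint, of norm at most $1$.

Fix $k_0$ and let $p_N(y)=\prod_{0\le l\le N,\ l\ne k_0}(y-y_l)/(y_{k_0}-y_l)$ for $N>k_0$. We have $|y_k|=|v|^{1-2k}$ for $k\ge1$. So for $k>N$, the valuation of $p_N(y_k)v^{k(k+1)}$ is $(k-N)^2+k+N$, up to a constant depending on $k_0$. Hence every spectral projection of $T_i$ is a limit of operators $p(F_iE_i)T_i$ with $p$ a polynomial, uniformly in $\lambda$. The same then holds for $T_i^2$.

Write $T=T_+T_-$ according to the two colors. Both factors are self-adjoint, so
$$
(T^*T)^h=T_-T_+^2T_-^2\cdots T_+^2T_-.
$$
Approximate each $T_i^2$ as above, and move the elements of $U$ to the left by [Lus, 37.1.2]. We see that $(T^*T)^h$ is a uniform limit of operators $uT_-T^h$ with $u\in U$. By (1), the norm of each of these tends to $0$ as $\lambda\to\infty$. Hence so does $\|(T^*T)^h\|=\|T\|^{2h}$. ∎

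### A Plancherel formula

For $\zeta\in Q$, let $\mathbb M_\zeta$ be $\mathbf f\otimes\mathbf f$ with the action (5), where $1_\zeta=1\otimes1$ has weight $\zeta$. By induction on the total degree, $1_\zeta$ generates $\mathbb M_\zeta$. Put
$$
\mathsf p_\lambda=v^{\lambda\cdot\lambda}\prod_{\alpha>0}\big(1-q^{(\lambda+\rho)\cdot\alpha}\big).
$$

**Proposition 5.4.** *There are homomorphisms $J_\lambda:\mathbb M_\zeta\to\mathrm{Hom}(V(\lambda)[\zeta],V(\lambda))$ sending $1_\zeta$ to the inclusion. They satisfy*
$$
v^{\zeta\cdot\zeta}(\eta,\eta)=\sum_\lambda\mathsf p_\lambda\,\mathrm{tr}\big(J_\lambda(\eta)^*J_\lambda(\eta)\big).
$$

*Proof.* For a monomial $u$ of weight zero in the $E_i,F_i$, put
$$
\delta_\zeta(u)=v^{\zeta\cdot\zeta}(u1_\zeta,1_\zeta)-\sum_\lambda\mathsf p_\lambda\,\mathrm{tr}\big(u\mid V(\lambda)[\zeta]\big).
$$
The sum converges. Both terms tend to $0$ as $\zeta\to\infty$, because of the Gaussian factors. We show that $\delta_\zeta(u)=0$ by induction on the length of $u$.

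The case $u=1$ is the classical expansion $\sum_{\zeta\in Q}v^{\zeta\cdot\zeta}e^\zeta=\sum_\lambda\mathsf p_\lambda\chi_\lambda$ of the theta function (cf. [Kos]). To check it, multiply by the Weyl denominator. The coefficient of $e^{\lambda+\rho}$ on the left is $\sum_w\det(w)\,v^{|\lambda+\rho-w\rho|^2}$, which equals $\mathsf p_\lambda$ by the denominator formula.

In general, the induction hypothesis lets us permute the letters of $u$ freely. Let $u^+=E_{i_1}\cdots E_{i_k}$ and $u^-=F_{j_1}\cdots F_{j_k}$ have weights $\pm\nu\ne0$. In (5), each power of $v$ equals $v^{(\mu\cdot\mu-\tilde\mu\cdot\tilde\mu)/2}$, where $\mu$ and $\tilde\mu$ are the source and target weights. By (5) and invariance under reversal, the two numbers
$$
v^{\zeta\cdot\zeta}(u^+u^-1_\zeta,1_\zeta)\qquad\text{and}\qquad v^{|\zeta-\nu|^2}(u^-u^+1_{\zeta-\nu},1_{\zeta-\nu})
$$
are both equal to
$$
v^{(|\zeta|^2+|\zeta-\nu|^2)/2}\,(\theta_{i_1}\cdots\theta_{i_k},\ \theta_{j_k}\cdots\theta_{j_1}).
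$$
Together with cyclicity of the trace, this gives
$$
\delta_\zeta(u^+u^-)=\delta_{\zeta-\nu}(u^-u^+)=\delta_{\zeta-\nu}(u^+u^-).
$$
A periodic function of $\zeta$ that tends to $0$ is zero. This completes the induction.

Applying the result to $u^*u$ gives the stated formula for $\eta=u1_\zeta$. All terms on the right are non-negative. So if $u1_\zeta=0$, then $u$ kills every $V(\lambda)[\zeta]$, and $J_\lambda$ is well defined. ∎

## 6 Pure gauge theories

We can now compute the trace for a pure gauge theory with Wilson lines. The last ingredient is Kostant's form of the Macdonald identity [Kos]. For $G$ simple and simply-laced, it states that
$$
\sum_\lambda\psi_\lambda\,\chi_\lambda(g)=\prod_{n\ge1}\det(1-q^n\mathrm{Ad}\,g). \tag{10}
$$
In physics, the coefficients $\psi_\lambda$ are known as the wave function of an irregular puncture [SXY].

**Theorem 6.1.** *Let $G$ be semisimple and simply-laced, and let $\chi,\chi'$ be characters of $G$. The coefficients of $W_\chi S_0$ have absolute value at most $1$ and tend to $0$. Moreover,*
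$$
(q)_\infty^{2r}\,\mathrm{Tr}\big(W_\chi S_0\;\overline{W_{\chi'}S_0}\big)=\int_G\chi(g)\,\chi'(g^{-1})\prod_{n\ge1}\det(1-q^n\mathrm{Ad}\,g)^2\,dg .
$$

*Proof.* We may assume that $\chi=\chi_V$ and $\chi'=\chi_{V'}$ are irreducible. Everything is then a product over the simple factors, so we may assume that $G$ is simple. If the weights of $V$ and $V'$ lie in different cosets of $Q$, both sides vanish. Otherwise we compute in two ways the trace on $\mathbb H$ of $\mathsf T^R\mathsf T^L$, where $\mathsf T^R=\mathsf T^R_1\cdots\mathsf T^R_r$ and $\mathsf T^L=\mathsf T^L_1\cdots\mathsf T^L_r$.

*Step 1: decomposition of $\mathbb H$.* Let $w,w'$ run over homogeneous orthogonal bases of $B^R$ and $(B')^R$. For the first action, $\mathbb M$ is an orthogonal sum of copies of $\mathbb M_\zeta$ with rescaled forms. There is one copy for each triple $(\mu',w,w')$, and it has $\zeta=|w'|-|w|-\mu'$.

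Since $\mathbb M_\zeta$ is generated by a vector of weight $\zeta$, the map $J_\lambda$ is its largest $V(\lambda)$-isotypic quotient. So the largest $V(\lambda)$-isotypic quotient of $\mathbb M$ is $V(\lambda)\otimes N_\lambda$, where
$$
\dim N_\lambda[\mu']=\sum_{w,w'}\dim V(\lambda)\big[\,|w'|-|w|-\mu'\,\big].
$$
By Lemma 5.1, the second action makes $N_\lambda$ a finite-dimensional $U$-module. Its character is $\chi_\lambda(g^{-1})\chi(g^{-1})\chi'(g)$.

By Proposition 5.4, the quotient maps give an isometry
$$
J:\mathbb H\longrightarrow\widehat{\bigoplus_\lambda}\;V(\lambda)[0]\otimes N_\lambda[0],
$$
for suitable positive forms on the spaces $N_\lambda[0]$. By Proposition 5.2, $J$ carries $\mathsf T^R$ to $T\otimes1$ and $\mathsf T^L$ to $1\otimes T$.

We claim that $J$ is onto. Its image is closed and stable under $T^h\otimes1$. By Lemma 5.3(1), this operator is diagonal, with eigenvalues tending to $0$, and each eigenspace is a finite sum of summands. Its spectral projections are norm limits of polynomials in it, so they preserve the image. Finally, $\mathbb M[0,0]$ maps onto any finite sum of summands, since the $V(\lambda)$ are pairwise non-isomorphic. This proves the claim.

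*Step 2: the spectral side.* By Lemma 5.3(3), $\mathsf T^R$ is compact, that is, a norm limit of operators of finite rank. By reversal, so is $\mathsf T^L$. On operators of finite rank we have $|\mathrm{tr}\,M|\le\|M\|$. Hence the trace extends continuously to compact operators, and it can be computed in any orthogonal decomposition into finite-dimensional blocks [Ser]. Step 1 and Lemma 5.3(2) give
$$
\mathrm{tr}(\mathsf T^R\mathsf T^L)=\sum_{\lambda,\lambda'}\psi_\lambda\psi_{\lambda'}\,[N_\lambda:V(\lambda')]=\int_G\chi(g)\,\chi'(g^{-1})\Big(\sum_\lambda\psi_\lambda\chi_\lambda(g)\Big)^2dg.
$$
By (10), this is the right side of the statement.

*Step 3: the quantum torus side.* Let $\Pi_x$ be the projection onto $B_x\otimes B'_x$. By definition,
$$
\Pi_y\mathsf T^L\Pi_x=(q)_\infty^r(-v)^{\mathrm{ht}(x-y)}\,K^L_{x-y}\otimes K^L_{x-y},
$$
and similarly for $\mathsf T^R$. Therefore
$$
\mathrm{tr}\big(\Pi_x\mathsf T^R\Pi_y\mathsf T^L\Pi_x\big)=(q)_\infty^{2r}\,c_V(x,y)\,c_{V'}(x,y).
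$$
Since $\mathsf T^R$ and $\mathsf T^L$ are both compact, these numbers tend to $0$, and their sum is $\mathrm{tr}(\mathsf T^R\mathsf T^L)$. Taking $V'=V$ shows that $c_V(x,y)\to0$. By Proposition 4.5, the sum is the left side of the statement. ∎

**Example 6.2.** Without Wilson lines, and for $G$ simple, we obtain
$$
(q)_\infty^{2r}\,\mathrm{Tr}\big(S_0\overline{S_0}\big)=\sum_\lambda\varepsilon(\lambda)^2\,q^{\lambda\cdot(\lambda+2\rho)/h}.
$$
This is $\sum_{k\ge0}q^{k(k+1)}$ for $SU(2)$, and $1+q^2+2q^4+\cdots$ for $SU(3)$. ◇

## 7 Quiver gauge theories

We return to the general setting of the Introduction. We show that each representation $V_f$ multiplies the spectrum generator by a series in the Wilson lines. Formula (1) then follows from Theorem 6.1.

Consider a fundamental representation of $SU(N)$. List its weights in increasing order as $\varpi_1,\dots,\varpi_N$, and put
$$
\delta_{2k-1}=(\varpi_k,\varpi_k),\qquad \delta_{2k}=(\varpi_k,\varpi_{k+1}).
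$$
The differences $\delta_{k+1}-\delta_k$ are the vectors $a_i,b_i$ of this factor. A direct computation gives
$$
\langle\delta_{k+1},\delta_k\rangle=1,\qquad \langle\delta_{k+2},\delta_k\rangle=\begin{cases}1&k\text{ even},\\0&k\text{ odd},\end{cases}\qquad \langle\delta_{k+d},\delta_k\rangle=0\quad(d\ge3). \tag{11}
$$

If $V_f$ is bifundamental, let $(\delta_k)_{k<2N}$ and $(\delta'_l)_{l<2M}$ be the chains of its two factors, with $\phi_f$ added to every $\delta'_l$. If $V_f$ is fundamental, take $M=1$ and $\delta'_1=\phi_f$. In both cases $\gamma_f=\delta_1+\delta_1'$.

Order the pairs $(k,l)$ by increasing $k+l$. For fixed $k+l$, take first the even $k$ in decreasing order, and then the odd $k$ in increasing order. With the factors in this order, put
$$
\mathcal E_f=\prod_{k,l}\mathbb E(X_{\delta_k+\delta'_l}).
$$
This is a version of the Baxter operators of [SS].

**Proposition 7.1.** *The BPS quiver has a maximal green sequence, and $S=\big(\prod_f\mathcal E_f\big)S_0$. Moreover, $\mathcal E_f\mathbb E_b=\mathbb E_b\,\sigma(\mathcal E_f)$, where $\sigma$ fixes the $\phi_f$.*

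*Proof.* Call a vector *inert* if it has the form $(\varpi,\varpi)+\phi$, with $\varpi$ antidominant and $\phi\in\mathbb Z^{\mathcal F}$. An inert vector pairs non-positively with every vector whose magnetic charge lies in $Q_+$. So it is unchanged by a mutation at another basis vector of that kind. In particular, mutations at the $\delta_k+\delta'_l$ do not affect the $\gamma_{f'}$ with $f'\ne f$. They also do not affect the $a_i,b_i$ of the other factors of $G$.

The remaining basis vectors are the consecutive differences, left entry minus right entry, in the list
$$
\delta_{2N-1},\ \dots,\ \delta_1,\ -\delta'_1,\ \dots,\ -\delta'_{2M-1}.
$$
We claim that we can mutate at the vectors $\delta_k+\delta_l'$ in the chosen order, and that each mutation exchanges the adjacent entries $\delta_k$ and $-\delta'_l$.

Assume this for the pairs before $(k,l)$. The list then consists of the blocks $\{\delta_{k+d},-\delta'_{l-d}\}$ in decreasing order of $d$, with undefined entries omitted. Pair each entry with $\gamma=\delta_k+\delta'_l$. By (11), the value is $\pm1$ on the blocks $d=\pm1$. It is $0$ on the block $d=0$ and on the blocks with $|d|\ge3$.

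On the block $d=\pm2$, the value of $\delta_{k+d}$ is $\pm1$ if $k$ is even and $0$ otherwise. The value of $-\delta'_{l-d}$ is $\pm1$ if $l$ is even and $0$ otherwise. If $k$ is even, the block $d=2$ has already been exchanged and the block $d=-2$ has not. If $k$ is odd, the opposite holds. In all cases the values weakly increase within these two blocks.

So the values weakly increase along the whole list, except for a drop by $1$ just before $\delta_k$ and a drop by $1$ just after $-\delta'_l$. The mutation therefore adds $\gamma$ to the differences adjacent to $\gamma$ and fixes the others. This proves the claim.

At the end, all the $a_i,b_i$ are restored, and $\gamma_f$ is replaced by the inert vector $\gamma_f'=-\delta_{2N-1}-\delta'_{2M-1}$. We can thus treat all $f\in\mathcal F$ in turn. We then apply the sequence of Proposition 2.3 to each simple factor. The final basis consists of the $-a_i$, the $-b_i$, and vectors with a negative $\phi_f$-coordinate. By Theorem 2.1 the sequence is maximal. This gives the formula for $S$.

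Finally, mutating at all the $b_i$ replaces the set $\{a_i,b_i\}$ by its image under $\sigma$. Both this mutation and $\sigma$ fix inert vectors. Hence the following two green sequences have the same final basis:

- the sequence of $\mathcal E_f$, followed by the $b_i$;
- the $b_i$, followed by the image under $\sigma$ of the sequence of $\mathcal E_f$.

Theorem 2.1 gives the last identity. ∎

**Theorem 7.2.** *Let $G$ be semisimple and simply-laced, and let each $V_f$ be fundamental or bifundamental. Then the coefficients of $S$ tend to $0$, and formula (1) holds.*

*Proof.* Expand
$$
\prod_f\prod_{n\ge0}\det\nolimits_{V_f}\big(1+q^{n+\frac12}u_fg\big)^{-1}=\sum_{\mathbf k\in\mathbb N^{\mathcal F}}u^{\mathbf k}\,\chi_{\mathbf k}(g).
$$
Each $\chi_{\mathbf k}$ is a finite combination of irreducible characters, with coefficients in $v^{|\mathbf k|}\mathbb Z[[q]]$.

The coefficient of $u^{\mathbf k}$ in $\prod_f\mathcal E_f$ is a Laurent polynomial, and it is conserved by Proposition 7.1. All the vectors $\delta_k+\delta'_l$ have magnetic charge in $Q_+$. Those of charge zero are the $(\varpi,\varpi)+\phi_f$, where $\varpi$ runs over the weights of $V_f$. So the electric part of this coefficient is $\chi_{\mathbf k}$. Lemma 4.4, whose proof applies to any semisimple $G$, identifies the coefficient with $W_{\chi_{\mathbf k}}$. Thus
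$$
S=\sum_{\mathbf k}u^{\mathbf k}\,W_{\chi_{\mathbf k}}S_0.
$$

By Theorem 6.1, the coefficients of the summand of index $\mathbf k$ tend to $0$ and are bounded by $|v|^{|\mathbf k|}$. Hence the coefficients of $S$ tend to $0$. We may therefore compute the trace summand by summand:
$$
(q)_\infty^{2r}\,\mathrm{Tr}\big(S\,\overline S\big)=\sum_{\mathbf k,\mathbf k'}u^{\mathbf k-\mathbf k'}\int_G\chi_{\mathbf k}(g)\,\chi_{\mathbf k'}(g^{-1})\prod_{n\ge1}\det(1-q^n\mathrm{Ad}\,g)^2\,dg.
$$
This is the right side of (1). ∎

**Example 7.3.** Theorem 7.2 applies to $SU(N)$ with any number of flavors, and in particular to the conformal theory with $2N$ flavors. Take $N=2$, the case left aside in [CS]. The coefficient of $q$ on both sides of (1) is
$$
\sum_{f,f'}u_fu_{f'}^{-1}+\sum_{f<f'}\big(u_fu_{f'}+u_f^{-1}u_{f'}^{-1}\big).
$$
This is the adjoint character of the flavor group $SO(8)$. ◇
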